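\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\bs}{\setminus}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title{Novikov's theorem for K\"ahler foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
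By a theorem of Novikov, a foliation of a closed three-manifold with finite fundamental group has a compact leaf. In higher dimensions this is false, even when the leaves are symplectic. We prove that it is true in every dimension for smooth codimension one foliations with K\"ahler leaves. It follows that Venugopalan's conjecture, that a closed simply connected manifold has no strong symplectic foliation, holds whenever the form is K\"ahler on the leaves. Both results come from a classification: a cooriented K\"ahler foliation without compact leaves has a transverse invariant measure, is transversely projective, or is pulled back from a three-manifold.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Compact leaves in dimension three}
All foliations in this paper have codimension one, and they are of class $C^\infty$ unless they are called topological. A {\em closed transversal} is a loop, not necessarily embedded, that is transverse to the leaves. Every foliation of a closed manifold has one. We use Novikov's theorem in the following form.

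\begin{proposition}\label{prop:nov}
{\rm(Novikov \cite{Nov}; Solodov \cite{Sol} for topological foliations)}
If a foliation of a closed three-manifold has no compact leaf, then no closed transversal is contractible.
\end{proposition}

\noindent An iterate of a closed transversal is again one. So the fundamental group of such a manifold is infinite, and every foliation of $\bS^3$ has a compact leaf.

\subsection{Higher dimensions}
Proposition \ref{prop:nov} holds in all dimensions for real analytic foliations (Haefliger \cite{Hae}), and for foliations with non-positively curved leaves (Stuck \cite{Stu}). In general it fails: by Meigniez \cite{Mei}, every hyperplane field on a closed manifold of dimension at least four is homotopic to a {\em minimal} foliation, that is, one whose leaves are all dense. One may then ask which geometric structures on the leaves restore the theorem. Mitsumatsu \cite{Mit} records this question and attributes it to Meigniez.

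Symplectic forms have been the main candidate. A leafwise symplectic form is not enough, since Gironella, Niederkr\"uger and Toussaint \cite{GNT} constructed symplectic foliations of $\bS^5$ with no compact leaf. Mart\'inez Torres \cite{MT} proposed to require that the form be {\em strong}, meaning that it extends to a closed two-form on the manifold. Venugopalan \cite{Ven} found a strong symplectic foliation with a contractible closed transversal. She conjectured that a closed manifold with a strong symplectic foliation is nevertheless never simply connected.

We show that Novikov's theorem holds once the leaves have a compatible complex structure. A {\em K\"ahler foliation} is a foliation $\F$ together with a smooth complex structure on $T\F$ and a smooth leafwise two-form $\om$, which make every leaf a K\"ahler manifold. In dimension three, any foliation with oriented leaves is K\"ahler. Other examples are Levi-flat hypersurfaces in K\"ahler manifolds, and flat circle bundles over compact K\"ahler manifolds.

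\begin{theorem}\label{thm:main}
Let $\F$ be a K\"ahler foliation of a closed connected manifold $M$. If $\F$ has no compact leaf, then every closed transversal has infinite order in $\pi_1(M)$. In particular, if $\pi_1(M)$ is finite, then $\F$ has a compact leaf.
\end{theorem}

Simply connected manifolds do carry K\"ahler foliations, such as the product of the Reeb foliation of $\bS^3$ with $\C P^{n-1}$. Theorem \ref{thm:main} does not require $\om$ to be strong. When it is strong, we obtain the K\"ahler case of Venugopalan's conjecture.

\begin{theorem}\label{thm:strong}
Suppose that a closed connected manifold $M$ has a foliation by complex manifolds, and a closed two-form that restricts to a K\"ahler form on each leaf. Then $\pi_1(M)$ is infinite.
\end{theorem}

We make no claim about strong symplectic foliations that have no compatible leafwise complex structure. Both theorems follow from a classification.

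\begin{theorem}\label{thm:class}
Let $\F$ be a cooriented K\"ahler foliation of a closed connected manifold $M$, with no compact leaf. Then at least one of the following holds.
\begin{enumerate}
\item\label{c:meas} $\F$ is minimal and has a transverse invariant measure.
\item\label{c:proj} $\F$ is minimal and transversely projective.
\item\label{c:fib} There is a closed topological three-manifold $B$, a topological foliation $\F_B$ of $B$ by Riemann surfaces, and a continuous surjection $\pi:M\to B$ with $\F=\pi^*\F_B$. The preimage of each leaf of $\F_B$ is a leaf of $\F$, on which $\pi$ is proper and holomorphic with connected fibers.
\end{enumerate}
\end{theorem}

\subsection{Method and related work}
Integration by parts along the leaves requires a transverse invariant measure, and in the main case there is none. The bundle of positive normal vectors, however, always has an infinite invariant measure. The second and third derivatives of the holonomy define square integrable cocycles on this bundle. From them we obtain a family of leafwise pluriharmonic functions that locally depend on a single complex variable. Their common level sets are either compact, which leads to case \eqref{c:fib}, or recurrent, which forces a projective structure.

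Several ingredients are adapted from earlier work. The $L^2$ vanishing arguments are those of Gromov \cite{Gro} and Li \cite{Li}, developed in \cite{ABR,NR} for K\"ahler manifolds with several ends. Navas \cite{Nav} used a square integrable derivative cocycle on an auxiliary space to study Kazhdan groups of circle diffeomorphisms. Producing flows by rescaling at a hyperbolic fixed point goes back to Nakai \cite{Nak} and Rebelo \cite{Reb}. The alternative in Theorem \ref{thm:class} resembles that of Corlette and Simpson \cite{CS} for local systems of rank two. Non-existence theorems for Levi-flat hypersurfaces, such as Siu's \cite{Siu}, use an ambient complex manifold, which we do not have. Our main dynamical inputs are theorems of Deroin and Kleptsyn \cite{DK} and of Duminy \cite{CaC}.

We construct the three-manifold in Section \ref{sec:fib}, and the pluriharmonic functions in Section \ref{sec:ph}. Section \ref{sec:min} treats minimal foliations, and Section \ref{sec:exc} treats the others. The theorems are proved in Section \ref{sec:end}.

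\section{Fibered leaves}\label{sec:fib}
In Sections \ref{sec:fib}--\ref{sec:exc}, $M$ is a closed connected manifold of dimension $2n+1\geq5$, and $\F$ is a cooriented K\"ahler foliation with no compact leaf. By \cite{Nir}, $M$ is covered by smooth charts $(z,t)\in\C^n\times\R$ in which $t$ is constant and $z$ is holomorphic on each plaque. We use only such charts. The leaves and their coverings are complete and have uniformly bounded geometry.

In this section we show that $M$ maps to a three-manifold if its leaves contain enough compact hypersurfaces. A {\em hypersurface} is an analytic subset of a leaf of pure complex codimension one. Its volume is the integral of $\om^{n-1}$. By Lelong's lower bound on volume, a compact connected hypersurface of volume at most $V$ has leafwise diameter at most a constant $d(V)$.

\begin{definition}
A leaf $L$ is {\em fibered} if there is a proper holomorphic map $\pi_L$, with connected fibers, from $L$ onto a Riemann surface. We write $\vol(L)$ for the volume of a regular fiber, and set $\vol(L)=\infty$ if $L$ is not fibered.
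\end{definition}

Since $L$ is not compact, neither is the Riemann surface. Hence every compact connected analytic subset of $L$ lies in a fiber, and the fibration is unique. We denote the fiber through $y$ by $F_y$.

\begin{proposition}\label{prop:base}
If $\vol(L)\leq V<\infty$ for all leaves $L$, then case \eqref{c:fib} of Theorem \ref{thm:class} holds.
\end{proposition}

The proof uses two lemmas. We refer to \cite{BM} for cycle spaces and for Bishop's compactness theorem.

\begin{lemma}\label{lem:crit}
{\rm(A criterion for fibering)}
If a leaf $L$ contains uncountably many irreducible compact hypersurfaces of volume at most $V$, then $\vol(L)\leq V$.
\end{lemma}

\begin{proof}
Some irreducible component $\cC$ of the cycle space of $L$ contains uncountably many of these hypersurfaces. The members of $\cC$ are homologous, so they have the same volume. The general member is irreducible, so all members are connected, and their diameters are bounded. By Bishop's theorem, the projection to $L$ of the incidence variety $\mathcal X\subset\cC\times L$ is proper. Its image is analytic and contains uncountably many hypersurfaces, so it is all of $L$.

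Let $H$ be an irreducible member. As $L$ is not compact, some member is disjoint from $H$. Hence $[H]\cdot[H]\cdot\om^{n-2}=0$. A member that contains $H$ equals $H$, because the volumes agree. Any other member meeting $H$ would make this intersection number positive. Therefore $H$ is disjoint from all other members.

It follows that $\mathcal X\to L$ is generically injective, and that $\cC$ is a curve. A point lying on infinitely many members would lie on all of them, which is impossible. So $\mathcal X\to L$ is finite and bimeromorphic, hence an isomorphism. The resulting map from $L$ to the normalization of $\cC$ is the required fibration.
\end{proof}

\begin{lemma}\label{lem:closed}
{\rm(Limits of fibers)}
Suppose $y_k\to y$ in $M$, and the leaves through $y_k$ have $\vol\leq V$. Then the leaf through $y$ has $\vol\leq V$, and every limit point of the fibers $F_{y_k}$ lies in $F_y$.
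\end{lemma}

\begin{proof}
Cover $M$ by finitely many charts, each relatively compact in a larger chart. By Lelong's bound, $F_{y_k}$ meets a bounded number of their plaques. By Bishop's theorem, the pieces in these plaques converge along a subsequence. The limit of $F_{y_k}$ is connected, and it is a finite union of analytic pieces lying in plaques. So it is a compact connected hypersurface in the leaf $L$ of $y$. It contains $y$ and has volume at most $V$.

Every point of $L$ is a limit of points of the same leaves. Thus $L$ is covered by such hypersurfaces, and Lemma \ref{lem:crit} applies. The limit hypersurface through $y$ lies in $F_y$ because it is connected.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:base}]
Let $F$ be a fiber in a leaf $L$. By Lemma \ref{lem:closed}, the fibers through points of $M$ near $F$ stay near $F$. Let $\bD\subset\C$ denote the unit disk.

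{\em Step 1: the holonomy along $F$ is trivial.} Suppose first that $F$ is regular. Cover it by charts $\bD^{n-1}\times\bD\times I$, each meeting $F$ in $\bD^{n-1}\times\{0\}\times\{0\}$. If a nearby fiber $F'$ meets a plaque of such a chart, the intersection is a branched cover of $\bD^{n-1}$. So the holonomy along a loop in $F$ maps the finite set of plaques met by $F'$ into itself. Being increasing, it fixes these plaques. Every nearby plaque is met by some $F'$, so the holonomy is trivial.

For a singular fiber, let $U$ be the preimage under $\pi_L$ of a small disk. The holonomy of $U\bs F$ is trivial on regular fibers, so it factors through the fundamental group $\Z$ of the punctured disk. A meridian of a component of $F$ has non-zero image in $\Z$ and is contractible in $U$. The group of germs of increasing maps is torsion-free, so the holonomy of $U\bs F$ is trivial. Since $\pi_1(U\bs F)\to\pi_1(U)$ is onto, so is that of $U$.

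Thus in both cases $F$ has a neighborhood $U\times I\subset M$ foliated by the slices $U\times\{t\}$. Choose a holomorphic disk $D$ transverse to $F$ at a smooth point of its support, with a coordinate $w$ in which $\pi_L|D=w^m$. Extend it in a chart to disks $D_t\subset U\times\{t\}$ with coordinate $w$. Let $U'\subset U$ be the preimage of a smaller disk, and shrink $I$. Then the fibers through $U'\times\{t\}$ lie in $U\times\{t\}$ and miss $\partial D_t$. They all meet $D_t$ in the same number $m_t\geq1$ of points, counted with multiplicity. Symmetric polynomials in the values of $w$ at these points are holomorphic functions on the base of the fibration.

{\em Step 2: $m_t=m$ for small $t$.} Suppose $F$ is regular, so that $m=1$. Let $b_t(y)$ be the mean of $w$ over $F_y\cap D_t$. By Lemma \ref{lem:closed}, $b_t\to\pi_L$ locally uniformly as $t\to0$. So $b_t$ is an embedding on a fixed smaller disk in $D_t$. Since $b_t$ factors through the fibration, a fiber near $F$ meets $D_t$ in a single point, with multiplicity one.

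If $F$ is singular, choose a regular fiber in $U'$ that meets $D$ transversely in $m$ points. Applying the regular case at each of these points gives $m_t=m$.

{\em Step 3: charts on the space of fibers.} For $y\in U'\times\{t\}$, let $z(y)$ be the product of the values of $w$ on $F_y\cap D_t$. The function $z$ is bounded, and holomorphic on each slice. By the regular case of Step 2, applied in the leaf of $y$, it is continuous at $y$ whenever $F_y$ is regular and transverse to $D_t$. Such points are dense in each slice, so $z$ is continuous everywhere by Montel's theorem.

For $t=0$ we have $z=\pm\pi_L$. By Rouch\'e's theorem, for small $t$ the restriction of $z$ to a smaller disk in $D_t$ takes each small value exactly $m$ times. Each fiber accounts for $m$ points. So each small value is taken on exactly one fiber in $U'\times\{t\}$.

Therefore $(z,t)$ maps a neighborhood of $F$ properly onto the product of a disk and an interval, and its level sets are exactly the fibers. These neighborhoods are unions of fibers and can be taken arbitrarily small. Hence the space $B$ of all fibers is a compact Hausdorff three-manifold, and the maps $(z,t)$ are foliated charts on it.
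\end{proof}

\section{Pluriharmonic functions}\label{sec:ph}
In Sections \ref{sec:ph}--\ref{sec:exc} we also assume that $\F$ has no transverse invariant measure. The operators $d$, $\partial$, $\bar\partial$, $\Delta$ act along the leaves, and $P_\tau=e^{\tau\Delta}$ is the leafwise heat semigroup.

Let $E\to M$ be the bundle of positive normal vectors. It is foliated by parallel transport under the linear holonomy, and its leaves cover those of $\F$. In a chart, write a normal vector as $p\,\partial_t$. The transverse measure $dt\,dp/p^2$ on $E$ does not depend on the chart. We integrate leafwise $2n$-forms on $E$ against it, and we define $L^2(E)$ using the leafwise volume form. Stokes' theorem holds for compactly supported leafwise forms.

\begin{lemma}\label{lem:barrier}
{\rm(Contraction)}
There are a norm $v:E\to(0,\infty)$ and constants $0<\theta<1$, $c_0>0$ such that $\Delta v^\theta\leq-c_0v^\theta$.
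\end{lemma}

\begin{proof}
For any norm $v$, the function $\Delta\log v$ descends to $M$. Its integral against an ergodic harmonic measure is the Lyapunov exponent of that measure \cite{Can}. By \cite[Theorems 1.1 and B]{DK}, a foliation with no invariant measure has finitely many minimal sets. Each carries a unique harmonic measure, whose exponent is negative, and every harmonic measure is a convex combination of these.

By the Hahn--Banach theorem, there is a smooth $\varphi$ on $M$ with $\Delta\log v+\Delta\varphi<0$. Indeed, otherwise some probability measure would annihilate all $\Delta\varphi$, and so be harmonic, while giving $\Delta\log v$ a non-negative integral. Replace $v$ by $e^\varphi v$. Since $\Delta v^\theta=v^\theta(\theta\Delta\log v+\theta^2|d\log v|^2)$, any small $\theta$ works.
\end{proof}

We fix a positively transverse vector field of norm one, and denote its flow by $R_s$. Then $E=M\times(0,\infty)$, and the measure on $E$ is the product of a smooth measure on $M$ with $dv/v^2$.

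We need the next result on $M$, and also on the completions of open saturated sets. So let $X$ be a manifold, possibly with boundary, immersed in $M$ in codimension zero. Assume that its boundary is tangent to the foliation and that its leaves cover leaves of $\F$. Assume also that $X$ has a proper smooth function with bounded leafwise gradient. We again write $E$ for the bundle over $X$. Since $d\log v$ is bounded, there are compactly supported functions $\eta_k\uparrow1$ on $E$ with $\sup|d\eta_k|\to0$.

Let $\kappa$ be a smooth real leafwise closed one-form on $E$, and let $\nabla=d+i\kappa$. On the universal cover of a leaf we have $\kappa=dk$, and multiplication by $e^{ik}$ turns $\nabla$ into $d$. The operators $\partial$, $\bar\partial$, $\Delta$, $P_\tau$ twisted by $\kappa$ are defined through this identification.

\begin{proposition}\label{prop:L2}
Let $A_0$ be a bounded smooth function on $E$ satisfying
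\[|\Delta A_0|\leq Cv^\theta,\qquad |\nabla A_0|+|\Delta A_0|\leq Cw.\]
Here $w\in L^2(E)$ is a bounded positive smooth function for which $d\log w$ and $\Delta\log w$ are bounded. Then the following hold.
\begin{enumerate}
\item $P_\tau A_0$ converges locally uniformly to a bounded continuous function $A$, and $|A-A_0|\leq Cv^\theta/c_0$.
\item $\partial\bar\partial A=0$ on every leaf.
\item If $A'$ arises in the same way from a pair $(\kappa',A_0')$, then $\partial A\wedge\partial A'=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The functions $A_\tau=P_\tau A_0$ are continuous on $E$, as in \cite{Can}. Indeed, along converging leaves the solutions of the heat equation subconverge to a bounded solution on the limit leaf, and such a solution is unique. By interior estimates, the leafwise derivatives of $A_\tau$ are continuous as well.

Recall that $P_\tau f\leq e^{c\tau}f$ whenever $f>0$ and $\Delta f\leq cf$. We have $\partial_\tau A_\tau=P_\tau\Delta A_0$, so $|\partial_\tau A_\tau|\leq Ce^{-c_0\tau}v^\theta$. This proves the first assertion. The limit $A$ is harmonic on the leaves.

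In the same way, $\partial_\tau A_\tau$ and $A_\tau-A_0$ are $O(w)$ for $\tau$ in bounded intervals. The function $w$ varies by a bounded factor on unit balls. By interior parabolic estimates, $\nabla A_\tau$ and $\nabla\partial_\tau A_\tau$ are $O(w)$, locally uniformly in $\tau\geq1$. Integrating by parts with the cutoffs $\eta_k$, we get
\[\frac d{d\tau}\|\nabla A_\tau\|^2=-2\|\Delta A_\tau\|^2\leq0\qquad(\tau\geq1).\]
By Fatou's lemma, $\nabla A\in L^2(E)$.

The form $\beta=\partial\bar\partial A=\nabla\bar\partial A$ is closed. It is primitive because $A$ is harmonic. So $\beta\wedge\bar\beta\wedge\om^{n-2}$ is a non-zero constant multiple of $|\beta|^2\om^n$. Stokes' theorem gives
\[\|\eta_k\beta\|^2\leq C\Big|\int\eta_k\,d\eta_k\wedge\bar\partial A\wedge\bar\beta\wedge\om^{n-2}\Big|
\leq C\sup|d\eta_k|\,\|\nabla A\|\,\|\eta_k\beta\|.\]
Hence $\beta=0$ almost everywhere, and so everywhere by continuity.

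Finally, the form $\gamma=\partial A\wedge\partial A'$ is closed and of type $(2,0)$. It differs from $\nabla(A\,\partial A')$ by a form of type $(1,1)$, whose product with $\bar\gamma\wedge\om^{n-2}$ is zero. The same computation gives
\[\|\eta_k\gamma\|^2\leq C\sup|d\eta_k|\,\sup|A|\,\|\nabla A'\|\,\|\eta_k\gamma\|,\]
so $\gamma=0$.
\end{proof}

\begin{remark}\label{rem:rank}
Let $u_1,u_2$ be real pluriharmonic functions on a connected complex manifold, with $u_1$ non-constant. If $du_1\wedge du_2\equiv0$, then $\partial u_2$ is a multiple of $\partial u_1$ by a real holomorphic function. So $u_2$ is an affine function of $u_1$. If $\partial u_1\wedge\partial u_2\equiv0$, then near a point where $\partial u_1\neq0$, the function $u_2$ is a harmonic function of a holomorphic $f$ with real part $u_1$. In that case the regular level sets of $(u_1,u_2)$ are hypersurfaces.
\end{remark}

We apply Proposition \ref{prop:L2} to the jets of the holonomy. We record the $3$-jet of an increasing map $g$ at a point as
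\[j=(\lam,\zeta,Q)=(g',\ g''/g',\ Sg),\]
where $S$ is the Schwarzian derivative. Jets act on $\R^2$, and so on measures on $\R^2$, by
\[j^*(\zeta',Q')=(\lam\zeta'+\zeta,\ \lam^2Q'+Q).\]
The chain rule says that $(j_2j_1)^*=j_1^*j_2^*$.

Let $\tilde L_x$ be the universal cover, based at $x$, of the leaf through $x$. For $y\in\tilde L_x$, let $j_y=(\lam_y,\zeta_y,Q_y)$ be the jet of the holonomy from $x$ to $y$, with both transversals parametrized by $R_s$. A {\em test function} is a real trigonometric polynomial on $\R^2$.

\begin{proposition}\label{prop:law}
There are probability measures $\mu_x$ on $\R^2$, depending weakly continuously on $x\in M$, with the following property. For $y\in\tilde L_x$, put $\Phi_x(y)=j_y^*\mu_y$. Then the functions $y\mapsto\int\psi\,d\Phi_x(y)$, for test functions $\psi$, are pluriharmonic. Any two of them satisfy $\partial u\wedge\partial u'=0$.
\end{proposition}

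\begin{proof}
Let $\xi\in\R^2$. On the universal cover of the leaf of $E$ through $(x,v)$, put $k(y)=\xi_1v\zeta_y+\xi_2v^2Q_y$. By the chain rule, a change of base point changes $k$ by a constant. So $\kappa=dk$ is a well-defined smooth leafwise form on $E$. Along with its leafwise derivatives, it is $O(v)$ for $v\leq2$.

Let $A_0=\chi(v)$, where $\chi=1$ on $(0,1]$ and $\chi=0$ on $[2,\infty)$. Proposition \ref{prop:L2} applies with $w=v/(1+v^2)$, which is square integrable for $dv/v^2$. Call the limit $A^\xi$.

Let $\mu_{x,\tau}$ be the image under $y\mapsto(\zeta_y,Q_y)$ of the heat kernel measure on $\tilde L_x$, centered at $x$. For the untwisted semigroup we have $P_\tau(1-\chi)\leq P_\tau v^\theta\to0$. Hence the Fourier transforms satisfy
\[\lim_{\tau\to\infty}\hat\mu_{x,\tau}(v\xi_1,v^2\xi_2)=A^\xi(x,v).\]
For $v\leq1$ we have $|A^\xi(x,v)-1|\leq Cv^\theta$, uniformly in $|\xi|\leq1$. So the limit of $\hat\mu_{x,\tau}$ is continuous at the origin. By L\'evy's continuity theorem, $\mu_{x,\tau}$ converges to a probability measure $\mu_x$, and $\mu_x$ is continuous in $x$.

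The Fourier transform of $\Phi_x(y)$ at $\xi$ is $e^{ik(y)}A^\xi(y,\lam_y)$, where $k$ is taken with $v=1$. Its complex conjugate is the transform at $-\xi$. The remaining assertions now follow from Proposition \ref{prop:L2}.
\end{proof}

\section{Minimal foliations}\label{sec:min}
The goal of this section is the following alternative.

\begin{proposition}\label{prop:min}
If $\F$ is minimal, then it is transversely projective or it has a fibered leaf.
\end{proposition}

Assume that $\F$ is minimal. By \cite{DK}, some leafwise loop has holonomy with derivative different from $1$. By minimality, fixed points of such holonomy maps are dense in every transversal. We call them {\em hyperbolic points}. At each of them, Sternberg's theorem \cite{Ste} gives a smooth coordinate $t$ in which the holonomy of the loop, or its inverse, is $t\mapsto ct$ with $0<c<1$. Since every leaf meets every transversal, $\F$ is transversely projective as soon as all holonomy maps within one small interval are M\"obius in such a coordinate.

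Suppose first that the $\zeta$-marginal of some $\mu_x$ is a Dirac mass. This means that $|\hat\mu_x(\xi_1,0)|=1$ for all $\xi_1$. The condition is closed, and it propagates along leaves by the maximum principle. So it holds everywhere. The positions of the Dirac masses then define a continuous affine connection $\zeta(t)$ on transversals, which is invariant under holonomy. In a linearizing coordinate $\zeta(t)=c\,\zeta(ct)$, so $\zeta=0$. Hence $\F$ is transversely affine, and the proposition holds.

From now on, no $\mu_x$ has a Dirac $\zeta$-marginal.

\begin{lemma}\label{lem:good}
There are a point $x_0$ and test functions $\psi_1,\psi_2$ of $\zeta$ alone, whose integrals against $\Phi_{x_0}$ have independent differentials at $x_0$.
\end{lemma}

\begin{proof}
Suppose not, and fix $x$. By Remark \ref{rem:rank}, the integrals against $\Phi_x$ of all test functions of $\zeta$ are affine functions of one of them. So the $\zeta$-marginals of the measures $\Phi_x(y)$ lie on a line segment, which is compact in the total variation norm.

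Since $P_\tau v^\theta\to0$, there are $y_k\in\tilde L_x$ with $\lam_{y_k}\to0$. The family $(\mu_y)_{y\in M}$ is tight, so the marginals of $\Phi_x(y_k)$ concentrate on intervals whose lengths tend to zero. A subsequence therefore converges in total variation to a Dirac mass. Then the marginals of $\mu_{y_k}$ have atoms whose masses tend to $1$. At a limit point of $y_k$ in $M$ the marginal is a Dirac mass, which is a contradiction.
\end{proof}

For a probability measure $\nu$, put $u(\nu)=(u_1(\nu),u_2(\nu))=(\int\psi_1d\nu,\int\psi_2d\nu)$. For $s$ in a small closed interval $I$ around $0$, write $x_s=R_s(x_0)$ and $\Phi_s=\Phi_{x_s}$. Let $f_s$ be the holomorphic function on $\tilde L_{x_s}$ that has real part $u_1\circ\Phi_s$ and is real at $x_s$.

Choose closed holomorphic disks $D_s$ through $x_s$, depending continuously on $s$, on which both $f_s$ and $u\circ\Phi_s$ are embeddings. Let $B_r\subset\R^2$ be the open disk of radius $r\eps$ centered at $u(\mu_{x_0})$. For small $\eps$ and $I$, the image of the interior of $D_s$ under $u\circ\Phi_s$ contains $\bar B_4$, and the image of $x_s$ lies in $B_1$. Let $D_s^r\subset D_s$ be the preimage of $B_r$. The {\em tube} $T_s\subset\tilde L_{x_s}$ is the component of $(u\circ\Phi_s)^{-1}(B_4)$ that contains $x_s$.

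\begin{lemma}\label{lem:tube}
{\rm(Tubes)}
There is a holomorphic map $p_s:T_s\to D_s$ with $\Phi_s=\Phi_s\circ p_s$ on $T_s$.
\end{lemma}

\begin{proof}
Let $W$ be the component containing $x_s$ of the preimage under $f_s$ of the interior of $f_s(D_s)$. Define $p_s=(f_s|D_s)^{-1}\circ f_s$ on $W$. By Remark \ref{rem:rank}, $\Phi_s=\Phi_s\circ p_s$ near $x_s$. Integrating against test functions and using the identity theorem, we see that this holds on all of $W$. Hence $u\circ\Phi_s$ maps $\partial W$ into the image of $\partial D_s$, which misses $B_4$. So $T_s\subset W$.
\end{proof}

Thus on the tubes, $\Phi_s$ takes values in the compact set $\K=\bigcup_s\Phi_s(D_s)$. No member of $\K$ has a Dirac $\zeta$-marginal. The convergence of types theorem controls $(\lam,\zeta)$, and tightness then controls $Q$. Therefore
\begin{equation}\label{eq:types}
\{j:\ j^*\mu_y\in\K\text{ for some }y\in M\}\quad\text{is a compact set of jets.}
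\end{equation}
Note that $u(j^*\nu)$ depends on $j$ only through its $2$-jet $(\lam,\zeta)$. Fix a compact symmetric neighborhood $\cN$ of the identity in the group of $2$-jets, such that $|u(j^*\nu)-u(\nu)|<\eps$ for $j\in\cN$ and $\nu\in\K$.

\begin{definition}
Let $j$ be a $3$-jet with source $s\in I$, target $s'\in I$, and $2$-jet in $\cN$. It is a {\em symmetry} if there is a holomorphic map $G:D_{s'}^3\to D_s$ with
\[\Phi_s\circ G=j^*\Phi_{s'}.\]
\end{definition}

Applying $u$ to this equation determines $G$. For every jet with $2$-jet in $\cN$, it determines a real analytic map on the connected set $D_{s'}^3$. So it suffices to check the definition on a non-empty open subset. The map $G$ sends $D_{s'}^1$ into $D_s^2$. It is close to the identity when $s'$ is close to $s$ and the $2$-jet is close to the identity. For a symmetry, $G$ is injective.

It follows that inverses and limits of symmetries are symmetries. A product of two symmetries is a symmetry, provided its $2$-jet lies in $\cN$. By tightness of $\K$, the Schwarzians of symmetries are uniformly bounded, and hence so are their third derivatives.

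\begin{lemma}\label{lem:conj}
{\rm(Conjugation by holonomy)}
Let $h$ be a holonomy map defined near $\bar s$, where $\bar s$ and $h(\bar s)$ are interior points of $I$. There are a neighborhood $J$ of $\bar s$ and $\eta>0$ with the following property. If $j$ is a symmetry from $s_1\in J$ to $s_2\in J$ with $|s_1-s_2|+|\lam-1|+|\zeta|<\eta$, then $hjh^{-1}$ is a symmetry.
\end{lemma}

\begin{proof}
Let $\gamma:[0,1]\to\tilde L_{x_{\bar s}}$ be a path with holonomy $h$, from $x_{\bar s}$ to a lift of $x_{h(\bar s)}$. Write $f=f_{\bar s}$. Near the end of $\gamma$ we have $\Phi_{\bar s}=h^*\Phi_{h(\bar s)}$, so $f$ factors through $p_{h(\bar s)}$. Hence $f$ is non-constant on the lifted disk $D_{h(\bar s)}$. Move the end-point slightly in this disk, to a point where the restriction of $f$ is regular. Then perturb $\gamma$ off the critical set of $f$, which is a proper analytic subset.

For small $J$, the path lifts to nearby paths $\gamma_i$ from $x_{s_i}$ to $D_{h(s_i)}$. Put $\Psi_1=\Phi_{s_1}$ and $\Psi_2=j^*\Phi_{s_2}$. Let $g_1=f_{s_1}$. Let $g_2$ be the holomorphic function with real part $u_1\circ\Psi_2$ that equals $g_1\circ G$ on $D_{s_2}^3$. As $J$ and $\eta$ shrink, both $g_i$ converge to $f$ near $\gamma$.

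By Remark \ref{rem:rank}, near $\gamma_i(\tau)$ we have $\Psi_i=\Lambda_{i,\tau}\circ g_i$, where the integrals of test functions against $\Lambda_{i,\tau}$ are harmonic. Restricting to a small disk through $\gamma(\tau)$ on which $f$ is an embedding shows that $\Lambda_{i,\tau}$ is defined on a disk around $f(\gamma(\tau))$. Its radius is independent of $j$ and $\tau$. For each $i$, the maps $\Lambda_{i,\tau}$ are analytic continuations of each other along $f\circ\gamma$. Since $j$ is a symmetry, $\Lambda_{1,0}=\Lambda_{2,0}$. Hence $\Lambda_{1,1}=\Lambda_{2,1}$.

Thus $G'=g_1^{-1}\circ g_2$ maps a non-empty open subset of $D^3_{h(s_2)}$ holomorphically to $D_{h(s_1)}$, and
\[h^*\Phi_{h(s_1)}\circ G'=j^*h^*\Phi_{h(s_2)}.\]
For small $\eta$ the $2$-jet of $hjh^{-1}$ lies in $\cN$, so $hjh^{-1}$ is a symmetry.
\end{proof}

\begin{lemma}\label{lem:return}
{\rm(Returns of a tube)}
Suppose the leaf of $x_0$ is not fibered. Then there are $\delta>0$ and smooth maps $r_k:[-\delta,\delta]\to I$ that converge to the identity in $C^2$, such that all $3$-jets of $r_k$ are symmetries, and no $r_k$ is the identity near $0$.
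\end{lemma}

\begin{proof}
We first show that holonomy is defined on a fixed interval along a tube. Let $\gamma$ be a leafwise path from $x_0$ along which $u\circ\Phi_0\in B_1$. Let $g_\tau$ be the holonomy of $\gamma|[0,\tau]$. The lift of $\gamma$ starting at $x_s$ is $\gamma_s(\tau)=R_{g_\tau(s)}(\gamma(\tau))$. We claim that for some $\delta>0$, independent of $\gamma$, these lifts exist for $|s|\leq2\delta$, and $u\circ\Phi_s\in B_2$ along them.

Suppose that for $|s|\leq s_*$ the lifts exist and $u\circ\Phi_s\in\bar B_2$ along them. Then they lie in the tubes. By \eqref{eq:types}, the $3$-jets of all $g_\tau$ on $[-s_*,s_*]$ lie in a fixed compact set. So $\gamma_s(\tau)$ is within $C|s|$ of $\gamma(\tau)$, and the $2$-jet of $g_\tau$ at $s$ is within $C|s|$ of its $2$-jet at $0$. The function $(j,y)\mapsto u(j^*\mu_y)$ is uniformly continuous on compact sets. Hence $u\circ\Phi_s\in B_{3/2}$ along the lifts, provided $s_*$ is at most a small constant $2\delta$. The claim follows by continuity in $s_*$.

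The map $\Phi_0$ descends to the holonomy cover $\hat L$ of the leaf of $x_0$. Let $\hat T\subset\hat L$ be the component of $(u\circ\Phi_0)^{-1}(B_{1/2})$ containing $x_0$. By Lemma \ref{lem:tube}, the level sets of $u\circ\Phi_0$ in $\hat T$ are hypersurfaces. If $\hat T$ were relatively compact, they would be compact. Their images would cover an open subset of the leaf, which would then be fibered by Lemma \ref{lem:crit}.

So there are paths $\gamma^k$ from $x_0$ in $\hat T$ whose end-points leave every compact subset of $\hat L$. We may assume that the end-points converge in $M$ to a point $y$. Extend the paths slightly so that they end on the flow line through $y$, at distinct points of $\hat L$. Bounded harmonic functions have bounded gradient, so $u\circ\Phi_0\in B_1$ along the extended paths for large $k$.

Let $g^k$ be their holonomy maps, from $[-2\delta,2\delta]$ to the flow line through $y$. They have distinct germs at $0$. They are bounded in $C^3$, with derivatives bounded below, so we may assume that they converge in $C^2$. Put $r_k=(g^{k+1})^{-1}\circ g^k$ on $[-\delta,\delta]$.

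Let $j$ be the jet of $r_k$ at $s$, and let $s'=r_k(s)$. For large $k$ its $2$-jet lies in $\cN$. Follow $\gamma^k_s$, and then $\gamma^{k+1}_{s'}$ backwards. Along the second part $\Phi_s=j^*\Phi_{s'}$, so $u\circ\Phi_s\in B_3$ there. Thus the whole path lies in $T_s$. The restriction of $p_s$ to the disk $D_{s'}$ near its end-point shows that $j$ is a symmetry.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:min}]
Suppose that no leaf is fibered, and let $r_k$ be as in Lemma \ref{lem:return}. We show that $\F$ is transversely projective.

{\em Step 1: infinitely many $r_k$ move the same hyperbolic point.} Choose a neighborhood $\cN_0$ of the identity with $\cN_0\cN_0\subset\cN$. Third derivatives of symmetries are bounded. So by Rolle's theorem there is $\delta_1<\delta/2$ with the following property. Suppose a map defined on a subinterval of $[-2\delta_1,2\delta_1]$ has three fixed points, and all its jets are symmetries. Then its $2$-jets lie in $\cN_0$, and its derivative is at least $1/2$.

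Suppose that $r_k$, for some large $k$, has three fixed points in $[-\delta_1,\delta_1]$. It also moves a point $e$ near $0$. One of the maps $r=r_k^{\pm1}$ sends into itself an interval that contains the three fixed points and a moved point. By induction on $m$, all jets of $r^m$ on this interval are symmetries with $2$-jets in $\cN_0$. So $(r^m)'\geq1/2$ for all $m$. This is impossible, since the iterates of the interval between a moved point and its image have disjoint interiors.

Among three hyperbolic points in $(-\delta_1,\delta_1)$, one is therefore moved by infinitely many $r_k$. We keep only these $r_k$. We work in the linearizing coordinate $t$ at that point, with holonomy $h(t)=ct$. A smooth change of coordinate does not affect closeness of jets to the identity, or boundedness of the Schwarzians of symmetries.

{\em Step 2: translations are symmetries.} Choose $\rho>0$ so small that Lemma \ref{lem:conj} applies to $h^{\pm1}$ on $[-2\rho,2\rho]$, and translations within this interval have $2$-jets in the interior of $\cN$. On $[-\rho,\rho]$ consider
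\[r_{k,m}(t)=h^{-m}r_kh^m(t)=c^{-m}r_k(c^mt).\]
As $k\to\infty$, its $2$-jets tend to the identity, uniformly in $m\geq0$. Fix a small $b>0$. Let $m_k$ be the largest $m$ with $c^{-m}|r_k(0)|\leq b$. Then $m_k\to\infty$. By Lemma \ref{lem:conj} and induction on $m$, all jets of $r_{k,m}$ are symmetries for large $k$ and $m\leq m_k$.

A subsequence of $r_{k,m_k}$ converges in $C^3$ to the translation by some $b'$ with $cb\leq|b'|\leq b$. Since $b$ is arbitrarily small, we may take products, inverses and limits. We find that the jet of the translation between any two points of $J_0=(-\rho/2,\rho/2)$ is a symmetry.

{\em Step 3: the holonomy is projective.} Let $g$ be a holonomy germ at $t_0\in J_0$, with $g(t_0)\in J_0$. The maps $\phi_b(t)=g^{-1}(g(t)+b)$ form the flow of the vector field $Y\partial_t=g^*\partial_t$, where $Y=1/g'$. By Lemma \ref{lem:conj}, the jet of $\phi_b$ at $t_0$ is a symmetry for small $b$. Composing with translations, we get a symmetry $(\lam_b,\zeta_b,Q_b)$ from $0$ to $0$, with
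\[\lam_b=1+O(b),\qquad\zeta_b=O(b),\qquad Q_b=bY'''(t_0)+O(b^2).\]
Its conjugate by $h^m$ is $(\lam_b,c^{-m}\zeta_b,c^{-2m}Q_b)$. By Lemma \ref{lem:conj}, this is a symmetry as long as $c^{-m}|\zeta_b|$ stays below a fixed constant. Schwarzians of symmetries are bounded, so $|Q_b|\leq C\zeta_b^2=O(b^2)$. Hence $Y'''(t_0)=0$. The same holds at nearby points, so $g^*\partial_t$ is a polynomial vector field of degree at most two.

For $t_0\in J_0$, let $\mathfrak g_{t_0}$ be the Lie algebra generated by all these germs $g^*\partial_t$ at $t_0$. It contains $\partial_t$ and is contained in $\mathfrak{sl}_2=\langle\partial_t,t\partial_t,t^2\partial_t\rangle$. So it is $\langle\partial_t\rangle$, $\langle\partial_t,t\partial_t\rangle$ or $\mathfrak{sl}_2$. Moreover, $g^*\mathfrak g_{g(t_0)}=\mathfrak g_{t_0}$ for every holonomy germ $g$ within $J_0$. In the first two cases $g$ preserves the line $\langle\partial_t\rangle$, so it is affine. In the third case it normalizes $\mathfrak{sl}_2$, so it is M\"obius. This proves the proposition.
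\end{proof}

\section{Exceptional minimal sets}\label{sec:exc}
If $\F$ is not minimal, the measures $\mu_x$ may be Dirac masses on some leaves only. We use the ends of leaves instead.

\begin{proposition}\label{prop:exc}
If $\F$ is not minimal, then $\vol(L)$ is finite and bounded, as $L$ ranges over all leaves.
\end{proposition}

Let $\Lambda$ be the union of the finitely many minimal sets. All of them are exceptional. Let $\hat U$ be the metric completion of a component $U$ of $M\bs\Lambda$. Its boundary consists of semiproper leaves of $\Lambda$, and every minimal set contains a boundary leaf of some $\hat U$. We use two structure theorems.
\begin{itemize}
\item (Dippolito \cite{Dip}, see \cite[Chapter 5]{CC}) The manifold $\hat U$ is the union of a compact set and finitely many {\em arms}. Each arm is a foliated interval bundle over a non-compact connected part of a boundary leaf. Its fibers are orbit segments of $R_s$, and their length $\ell$ tends to zero at infinity.
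\item (Duminy \cite{CaC}) A semiproper leaf of an exceptional minimal set has a Cantor set of ends.
\end{itemize}
No leaf of $\hat U$ is relatively compact in $\hat U$. Indeed, its closure would contain a boundary leaf, which is closed in $\hat U$ and non-compact.

Extend $\ell$ to a positive smooth function on $\hat U$, and put $\sigma=v/\ell$ on $E$. Consider a chart in which an arm lies between the plaques $t_0$ and $t_1$. There $\ell=(t_1-t_0)\,a(z,t,t_0,t_1)$, where $a$ is smooth and $a(z,t,t,t)$ is the norm of $\partial_t$. Since $t_0$ and $t_1$ are constant on plaques, this gives
\begin{equation}\label{eq:sigma}
|d\log\sigma|+|\Delta\log\sigma|\leq C\ell.
\end{equation}
In particular, $\log\ell$ is a proper function with bounded leafwise gradient, so Proposition \ref{prop:L2} applies to $X=\hat U$. By Lemma \ref{lem:barrier} and \eqref{eq:sigma}, there is $\ell_0>0$ such that $\{\ell\leq\ell_0\}$ lies in the arms, and $\Delta\ell^\theta\leq-\frac12c_0\ell^\theta$ on this set.

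\begin{lemma}\label{lem:ends}
{\rm(Functions from ends)}
For every leaf $L$ of $\hat U$, there are non-negative continuous leafwise pluriharmonic functions $u_1,u_2$ on $\hat U$, and $A_1$ on $E$, such that
\begin{enumerate}
\item $\partial u_1\wedge\partial u_2=0$ and $\partial u_1\wedge\partial A_1=0$;
\item $du_1\wedge du_2\not\equiv0$ on $L$, and all but three level sets of $u=(u_1,u_2)$ are compact in $\hat U$;
\item $u_1(x)=\int_0^\infty A_1(x,v)\,dv/v$, and $A_1(x,v)\to0$ as $v\to0$, locally uniformly in $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The leaf $L$ goes to infinity in some arm. By Duminy's theorem, after removing a compact set, this arm contains three disjoint arms on which $\ell<\ell_0$. The part of $L$ in the original arm covers its base, so $L$ goes to infinity in each of the three. For $i=1,2$, let $\chi_i\geq0$ be a smooth function supported in the $i$-th of these arms, and equal to $1$ outside a compact subset of it. Choose $\rho\in C_c^\infty(0,\infty)$ with $\rho\geq0$ and $\int\rho(\sigma)\,d\sigma/\sigma=1$.

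Take $\kappa=0$ and $A_{i,0}=\chi_i\,\rho(\sigma)$. By \eqref{eq:sigma}, the functions $|dA_{i,0}|$ and $|\Delta A_{i,0}|$ are $O(\ell)$. They vanish unless $\ell<\ell_0$ and $\sigma\in\supp\rho$. So they are $O(v^\theta)$, and they are $O(w)$ for $w=\ell\sigma/(1+\sigma^2)$. We have $\int_0^\infty w^2\,dv/v^2\leq C\ell$, and $U$ has finite volume, so $w\in L^2(E)$.

Proposition \ref{prop:L2} gives pluriharmonic functions $A_i\geq0$, which tend to zero with $v$, locally uniformly. Define $u_i=\int A_i\,dv/v$.

The function $b=\min(\ell,\ell_0)^\theta$ satisfies $\Delta b\leq-\frac12c_0\ell^\theta\,1_{\{\ell<\ell_0\}}$ weakly. Integration against $dv/v$ commutes with $P_\tau$. Hence
\begin{equation}\label{eq:ui}
|u_i-P_\tau\chi_i|\leq C\int_\tau^\infty P_{\tau'}\big(\ell^\theta\,1_{\{\ell<\ell_0\}}\big)\,d\tau'\leq C'P_\tau b .
\end{equation}
The continuous functions $P_\tau b$ decrease to an upper semicontinuous, leafwise harmonic function that tends to zero at infinity. If it had a positive maximum, it would be constant on a leaf, and that leaf would be relatively compact. So the limit is zero, and the convergence is locally uniform by Dini's theorem. By \eqref{eq:ui}, $u_i$ is continuous.

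On the universal cover of a leaf, $u_i$ is an increasing limit of integrals of pluriharmonic functions. So it is pluriharmonic, and the convergence holds with derivatives. For a constant $c>0$, the function $A_i(x,cv)$ arises in the same way from $\rho(c\sigma)$. Integrating the last assertion of Proposition \ref{prop:L2} therefore proves (1).

Finally, \eqref{eq:ui} with $\tau=0$ shows that $u-(\chi_1,\chi_2)$ tends to zero at infinity. So the level sets of $u$ are compact, except over $(1,0)$, $(0,1)$ and $(0,0)$. These three points lie in the closure of $u(L)$ and are not collinear. By Remark \ref{rem:rank}, $du_1\wedge du_2\not\equiv0$ on $L$.
\end{proof}

\begin{lemma}\label{lem:open}
{\rm(Deformation of fibers)}
Let $L$ be a fibered leaf of $\hat U$. There are regular fibers $F\subset L$, with dense union, that have the following properties. The holonomy of $F$ in $\hat U$ is trivial, so that $F$ lifts to submanifolds $F^t$ of the nearby leaves $L_t$. These leaves are fibered, and $\vol(L_t)=\int_{F^t}\om^{n-1}$.
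\end{lemma}

\begin{proof}
Take $u$ and $A_1$ from Lemma \ref{lem:ends}. The map $u$ is constant on the fibers of $L$. Let $F$ be a regular fiber along which $du_1\wedge du_2\neq0$; the union of such fibers is dense. Leafwise derivatives of $u$ are continuous on $\hat U$. So the level set $Y$ of $u$ containing $F$ meets each nearby plaque in a graph over a piece of $F$. These graphs are hypersurfaces. Along them, $A_1$ is invariant under parallel transport, because $\partial u_1\wedge\partial A_1=0$. By the maximum principle $u_1>0$ on $L$, so $u_1>0$ near $F$.

Suppose a loop in $F$ has non-trivial holonomy $g$ in $\hat U$. After replacing $g$ by its inverse if necessary, it moves some small $t$ towards $0$. The iterates of the interval between $g(t)$ and $t$ have disjoint interiors. So $\sum_k(g^k)'$ is integrable on that interval, and $(g^k)'(t_1)\to0$ for some $t_1$ in it.

Start at a point $y_0\in Y$ in the plaque $t_1$, and choose $v_0$ with $A_1(y_0,v_0)>0$. Following $Y$ repeatedly around the loop, we reach points $(y_k,v_k)$ with $y_k$ near $F$ and $v_k\to0$. But $A_1(y_k,v_k)=A_1(y_0,v_0)$, which contradicts Lemma \ref{lem:ends}.

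Thus the holonomy is trivial. The level sets of $u$ near $F^t$ in $L_t$ are then compact connected hypersurfaces isotopic to $F^t$. By Lemma \ref{lem:crit}, $L_t$ is fibered. All but countably many of these level sets are regular fibers, which gives the formula.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exc}]
A boundary leaf is closed in $\hat U$. By Lemma \ref{lem:ends} and Sard's theorem, it contains uncountably many compact hypersurfaces, so it is fibered. Each of the finitely many minimal sets contains such a leaf, and the leaf is dense in it. By Lemma \ref{lem:closed}, there is $V$ such that $\vol(L)\leq V$ for all $L\subset\Lambda$.

Consider an orbit segment of $R_s$ in some $\hat U$ that starts on the boundary, parametrized by length $s$. Let $V(s)$ be the value of $\vol$ on the leaf at parameter $s$. By Lemma \ref{lem:open}, the set where $V(s)<\infty$ is open, and $V(s)$ is smooth there.

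Suppose $V(s)\leq V+1$. Choose the fiber $F$ in Lemma \ref{lem:open} within leafwise distance $1$ of the point with parameter $s$. Then all of $F$ is within distance $1+d(V+1)$ of that point. So the lifts of $F$ along the flow lines move with speed bounded in terms of $V$. Extend $\om$ to a two-form on $M$. The derivative of $\int_{F^t}\om^{n-1}$ is the integral over $F$ of the contraction of the velocity with the exterior derivative of $\om^{n-1}$. Hence $|V'(s)|\leq K$, where $K$ depends only on $V$ and on the K\"ahler foliation.

The condition $V(s)\leq V+1$ is closed by Lemma \ref{lem:closed}. It therefore holds for all $s\leq1/2K$ on the segment. Every leaf of $U$ goes to infinity in an arm, where $\ell\to0$, so it meets such a short segment. Thus $\vol(L)\leq V+1$ for every leaf of $\F$.
\end{proof}

\section{Proofs of the theorems}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:class}]
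If $\dim M=3$, take $B=M$. So let $\dim M\geq5$.

Suppose $\F$ has a transverse invariant measure. Its support contains a minimal set. If this set were exceptional, Sacksteder's theorem \cite{Sac} would give a holonomy contraction fixing one of its points. A punctured transverse neighborhood of that point would have measure zero, although it meets the support. So the minimal set is $M$, and case \eqref{c:meas} holds.

Now suppose there is no invariant measure. If $\F$ is minimal, Proposition \ref{prop:min} gives either case \eqref{c:proj} or a fibered leaf. That leaf is dense, so $\vol$ is bounded by Lemma \ref{lem:closed}. If $\F$ is not minimal, $\vol$ is bounded by Proposition \ref{prop:exc}. When $\vol$ is bounded, Proposition \ref{prop:base} gives case \eqref{c:fib}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to show that no closed transversal $\gamma$ is contractible. A contractible loop lifts to any covering, so we may assume that $\F$ is cooriented. We apply Theorem \ref{thm:class}.

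In case \eqref{c:meas}, the invariant measure has full support. It defines a class in $H^1(M;\R)$ whose value on $\gamma$ is, up to sign, the measure of $\gamma$. This is non-zero.

In case \eqref{c:proj}, the projective structure has a developing map from the universal cover of $M$ to the universal cover $\R$ of $\R P^1$. It is strictly monotone along a lift of $\gamma$, so the lift is not closed.

In case \eqref{c:fib}, the loop $\pi\circ\gamma$ is a closed transversal of $\F_B$. Since $\pi$ is proper on leaves, $\F_B$ has no compact leaf. By Proposition \ref{prop:nov}, $\pi\circ\gamma$ is not contractible, and so neither is $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
If $\pi_1(M)$ is finite, we may pass to the universal cover and assume that $M$ is simply connected. By Theorem \ref{thm:main}, there is a compact leaf $L$. We conclude with an observation from \cite{Ven}. The closed form $\om^n$ has positive integral over $L$, so $H^{2n}(M;\R)\neq0$. By Poincar\'e duality $H_1(M;\R)\neq0$, which is a contradiction.
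\end{proof}

\end{document}
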